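\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\hd{\mathrm{hd}}
\newcommand\sg{\mathrm{sg}}
\newcommand\Lo{\mathrm{Lo}}
\newcommand\Up{\mathrm{Up}}
\newcommand\col{\mathrm{col}}
\newcommand\clash{\bowtie}
\newcommand\TT{\mathbb{T}}
\newcommand\up{{\uparrow}}
\newcommand\dn{{\downarrow}}
\newcommand\UP{{\Uparrow}}
\newcommand\DN{{\Downarrow}}

\title{The decidability of non-structural subtype entailment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Non-structural subtyping orders finite or recursive types between a least and a greatest
type. Simplifying the constraints produced by type inference in this setting calls for a
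test of entailment: does every solution of a set of subtype constraints satisfy a further
constraint? The decidability of this problem has been open since 1996, even for a single
binary type constructor.

We prove that the problem is decidable for every finite signature of covariant and
contravariant constructors, over finite, regular and arbitrary types. In a manner resembling the
machine-based approach to subtyping of Pasquale and Garc\'ia-P\'erez, we promote terms under
a stack of pending eliminations. Entailment fails exactly when some stack passes a test from
which transitivity has been eliminated. Our main contribution is a computable bound on the
length of the shortest such stack. We obtain it by reassembling a long stack from some of
its own pieces, which we select using Kruskal's tree theorem and a leading-monomial argument.
\end{abstract}

\section{Introduction}

Type inference with subtyping describes a program by a set of inequalities between types.
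In \emph{non-structural} subtyping \cite{AC93} there is a least type $\bot$ and a greatest
type $\top$, so that types of different shapes may be comparable. Satisfiability of such
inequalities is well understood \cite{KPS94,PO95,PWO97}. To remove a redundant inequality,
or to check that a simplification preserves solutions, one needs to solve a second problem.

\begin{quote}
\textbf{Non-structural subtype entailment.} Given a finite set $\Gamma$ of inequalities and
an inequality $u\le v$, does every solution of $\Gamma$ satisfy $u\le v$?
\end{quote}

The question goes back to the work of Pottier \cite{Pot96} and of Trifonov and Smith
\cite{TS96}, and it appears in the TLCA list of open problems \cite{TLCA}. Henglein and Rehof
proved it PSPACE-hard \cite{HR98}, and decision procedures exist for some fragments
\cite{NP99,SANPT02}. To our knowledge, decidability has remained open even when the signature
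consists of $\bot$, $\top$ and one binary constructor. In this paper we settle the general
case.

\begin{theorem}[Entailment is decidable]\label{thm:main}
There is an algorithm that takes a finite signature, a finite set $\Gamma$ of inequalities
and an inequality $u\le v$, and decides whether $\Gamma$ entails $u\le v$. This holds over
finite types, over regular types and over arbitrary types. The signature may contain any
number of constructors, of any arities and variances, and a finite lattice of base types.
\end{theorem}

Our presentation resembles the treatment of Pure Subtype Systems by Pasquale and
Garc\'ia-P\'erez \cite{PG26}. They index the \emph{promotion} of a term to its bounds by a
stack of pending operands, as in the Krivine machine. A variable is then associated with what
the stack actually holds, which a bound alone would forget, and transitive derivations
flatten into two reduction sequences with a common end. We use a similar arrangement for
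constraints. Our stacks hold pending projections, and they describe a place where $u\le v$
might fail. We promote $u$ and demote $v$ under the same stack $s$, and we associate each
term that we meet with the part of $s$ that remains.

The difficulty lies in the following configuration, where the two runs reach the same term
$t$ after consuming different amounts of the stack.
\[
\begin{array}{ccc}
\langle u,s\rangle & \xrightarrow{\ \text{promotion}\ }{}^{\!*} & \langle t,s_i\rangle\\[2pt]
 & & ?\\[2pt]
\langle v,s\rangle & \xrightarrow{\ \text{demotion}\ }{}^{\!*} & \langle t,s_j\rangle
\end{array}
\]
Whether this is contradictory depends on the first place where the suffixes $s_i$ and $s_j$
differ. The machine has finitely many states, but the usual pumping argument does not bound
$s$. Removing a loop changes the suffixes, and may create a contradiction that was not there
before.

We use a different way to shorten a stack. We cut it into blocks twice, once coarsely and
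once finely, and replace each coarse block by a single fine block. If the replacement
respects a certain tree, and keeps unequal things unequal, then it creates no contradiction.
A well-quasi-ordering argument shows that every sufficiently long stack can be shortened.

This paper makes three contributions.
\begin{itemize}
\item We characterise the failure of entailment by the existence of a stack, which we call a
  witness. This extends to arbitrary signatures a characterisation by Niehren and Priesnitz
  for one constructor \cite{NP03}.
\item We prove an exchange lemma that turns a witness into a shorter one.
\item We derive a computable bound on shortest witnesses, and hence Theorem~\ref{thm:main}.
\end{itemize}

Section~\ref{sec:machine} defines the problem and the machine. Section~\ref{sec:trans} gives
the characterisation, and Section~\ref{sec:decision} the bound. Sections~\ref{sec:related}
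to~\ref{sec:conclusion} contain the comparison with earlier work, some remaining questions
and a summary. Complete proofs are in the appendices.

\section{Machine-based subtype entailment}\label{sec:machine}

A \emph{signature} is a finite lattice of \emph{heads}, each with an arity. Its least and
greatest elements $\bot\neq\top$ have arity $0$. A head of positive arity is a
\emph{constructor}, and it is comparable only with itself, $\bot$ and $\top$. A
\emph{selector} is a pair $(f,j)$ of a constructor and one of its argument positions. The
signature gives each selector a sign $\sg(f,j)\in\{+,-\}$, its variance. The sign of a word
of selectors is the product of the signs of its letters. For a binary relation $R$ we write
$R^+$ for $R$ and $R^-$ for its converse. The standard example has heads $\bot$, $\top$,
$\times$ and $\to$, with $(\to,1)$ as its only negative selector.

A \emph{type} $\tau$ is a finite or infinite tree of heads that respects arities. We write
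$\hd(\tau)$ for its root and $\tau_j$ for its $j$-th child. \emph{Subtyping} is the largest
relation $\le$ such that $\tau\le\tau'$ implies
\[
\hd(\tau)\le\hd(\tau'),\qquad\text{and}\qquad
\tau_j\le^{\sg(f,j)}\tau'_j\ \text{ for all $j$, if both heads are the constructor $f$.}
\]
It is a partial order. A type is \emph{regular} if it has finitely many distinct subtrees.
Throughout, $\TT$ is the set of finite types, of regular types, or of all types.

\emph{Terms} are built from variables and heads, and are finite. A \emph{context} $\Gamma$ is
a finite set of inequalities between terms. A \emph{solution} in $\TT$ is an assignment
$\rho$ of elements of $\TT$ to the variables that satisfies all of them. We write
$\Gamma\models_\TT u\le v$ if $\rho u\le\rho v$ for every solution $\rho$ in $\TT$.

Fix $\Gamma$, $u$ and $v$, and let $N$ be the finite set of their subterms. The
\emph{closure} $\sqsubseteq$ is the least preorder on $N$ that contains $\Gamma$ and in which
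$f(\vec t\,)\sqsubseteq f(\vec t\,')$ implies $t_j\sqsubseteq^{\sg(f,j)}t'_j$ for all $j$. It
is computable, and $t\sqsubseteq t'$ implies $\rho t\le\rho t'$ for every solution $\rho$.
For $C\subseteq N$, we write $\up C$ and $\dn C$ for the upward and downward closures of $C$
under $\sqsubseteq$.

\paragraph*{Stacks and probes}
A \emph{verdict} is a pair $\langle h,k\rangle$ of heads with $h\not\le k$. A \emph{letter}
is a selector or a verdict. A \emph{stack} is a word $s=a_0\cdots a_n$ whose last letter is a
verdict and whose other letters are selectors. Its \emph{positions} are $0,\dots,n$, and
$s_i$ is the stack $a_i\cdots a_n$. No stack is a proper prefix of another.

Each letter $a$ has two heads $a^+$ and $a^-$. Both are $f$ if $a=(f,j)$, and they are $h$
and $k$ respectively if $a=\langle h,k\rangle$. Put $\bot^+=\bot$ and $\bot^-=\top$. A stack
$s$ with first letter $a$ determines two finite types, its \emph{lower probe} $p^+(s)$ and
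its \emph{upper probe} $p^-(s)$. The head of $p^\epsilon(s)$ is $h=a^\epsilon$, and its
$j$-th child, where $\delta=\sg(h,j)$, is
\[
p^{\epsilon\delta}(s_1)\quad\text{if $a$ is the selector $(h,j)$,}\qquad\qquad
\bot^{\epsilon\delta}\quad\text{otherwise.}
\]
Thus the probes follow the selectors of $s$ down to the two heads of the verdict, and impose
nothing elsewhere. We say that $s$ \emph{clashes with} $s'$, written $s\clash s'$, if
$p^+(s)\not\le p^-(s')$. This relation need not be symmetric.

\begin{lemma}[Probes]\label{lem:probes}
Let $s$ and $s'$ be stacks.
\begin{enumerate}
\item For every word $z$ of selectors, $zs\clash zs'$ if and only if $s\clash^{\sg(z)}s'$.
\item If $s$ and $s'$ begin with different letters $a$ and $b$, then $s\clash s'$ if and only
  if $a^+\not\le b^-$.
\item We have $s\clash s$.
\item For types $\tau$ and $\tau'$, we have $\tau\not\le\tau'$ if and only if
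  $p^+(s'')\le\tau$ and $\tau'\le p^-(s'')$ for some stack $s''$.
\end{enumerate}
\end{lemma}

By the first two items, whether two different stacks clash depends only on the sign of their
longest common prefix and on the two letters that follow it.

\paragraph*{The machine}
A \emph{state} is a triple $(A,B,\epsilon)$ with $A,B\subseteq N$ and $\epsilon$ a sign. Let
$Q$ be the finite set of states. The set $A$ collects the terms reached by promotion, and $B$
those reached by demotion. For a selector $a=(f,j)$, put
$C/a=\{t_j\mid f(\vec t\,)\in C\}$. The machine starts in $(\up\{u\},\dn\{v\},+)$ and pops
selectors by two rules:
\[
\begin{array}{llll}
\textsc{Pop-Co} & (A,B,\epsilon)\ \xrightarrow{\,a\,}\ (\up(A/a),\ \dn(B/a),\ \epsilon)
  & \text{if }\sg(a)=+,\\[4pt]
\textsc{Pop-Contra} & (A,B,\epsilon)\ \xrightarrow{\,a\,}\ (\up(B/a),\ \dn(A/a),\ -\epsilon)
  & \text{if }\sg(a)=-.
\end{array}
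\]
For a stack $s=a_0\cdots a_n$, the \emph{state at position} $i$ is the state
$q_i=(A_i,B_i,\epsilon_i)$ reached after popping $a_0\cdots a_{i-1}$. The intended invariant
is that the terms of $A_i$ lie above $p^+(s_i)$ and those of $B_i$ lie below $p^-(s_i)$.

\section{Transitivity elimination}\label{sec:trans}

By Lemma~\ref{lem:probes}, entailment fails exactly when $\Gamma$ is satisfiable together
with $p^+(s)\le u$ and $v\le p^-(s)$, for some stack $s$. A refutation of these inequalities
could alternate transitivity and decomposition many times. We show that it suffices to look
for a head mismatch in one run, or for a single meeting of the two runs.

\begin{definition}[Witness]
A stack $s=a_0\cdots a_n$ is a \emph{witness} if the following hold for all positions $i$
and $j$.
\begin{description}
\item[(W1)] Every non-variable $t\in A_i$ has $a_i^+\le\hd(t)$, and every non-variable
  $t\in B_i$ has $\hd(t)\le a_i^-$.
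\item[(W2)] If $A_i\cap B_j\neq\emptyset$, then $s_i\clash s_j$ does not hold.
\end{description}
\end{definition}

\begin{theorem}[One meeting suffices]\label{thm:witness}
Suppose that $\Gamma$ has a solution in $\TT$. Then $\Gamma\not\models_\TT u\le v$ if and
only if there is a witness.
\end{theorem}

The choice of $\TT$ matters only in the hypothesis, which can be checked by known methods
\cite{KPS94,PO95,PWO97}. We include a proof that covers our signatures.

\begin{proposition}[Satisfiability]\label{prop:sat}
It is decidable whether $\Gamma$ has a solution in $\TT$.
\end{proposition}

\paragraph*{Example of a witness}
Let $\Gamma=\{x\le y\times y,\ x\times x\le y\}$, and consider the goal $x\le y$. We have
$A_0=\{x,y\times y\}$ and $B_0=\{y,x\times x\}$. By (W1), a witness begins with a selector of
$\times$. Then $A_1=\{y\}$, $B_1=\{x\}$, and all later sets are empty. The runs meet at $x$
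and at $y$, each time with different remaining stacks. Condition (W2) forbids both
$s_0\clash s_1$ and $s_1\clash s_0$.

A stack $(\times,1)^n\langle h,k\rangle$ fails this test, since it would require
$h\le\times\le k$. The stack $(\times,1)(\times,2)\langle\top,\bot\rangle$ passes it. Its
probes $x=(\bot\times\top)\times\bot$ and $y=(\top\times\bot)\times\top$ form a solution with
$x\not\le y$. For a unary covariant $f$, in a signature with no other constructor, the second
kind of stack is unavailable. Accordingly $\{x\le f(y),\ f(x)\le y\}$ does entail $x\le y$,
although $x\sqsubseteq y$ fails.

\section{A decision procedure}\label{sec:decision}

It is decidable whether a given stack is a witness, so it remains to bound the search. In
this section $s=a_0\cdots a_n$ is a witness of least length.

\paragraph*{Blocks}
A word $\pi$ of selectors \emph{occurs at} position $i$ if it is a prefix of $s_i$.
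Occurrences may overlap, and the empty word occurs at every position. Suppose that $\pi$
occurs at exactly $m\ge1$ positions. Cutting $s$ just before each of them gives
\[
s=X_0X_1\cdots X_m ,
\]
where only the \emph{block} $X_0$ can be empty. We define
\[
S_b=X_bX_{b+1}\cdots X_m,\qquad E_b=X_b\,\pi\ \ (b<m),\qquad E_m=X_m .
\]
The \emph{extended block} $E_b$ is a prefix of $S_b$. For $b\ge1$ it begins with $\pi$.

Two words \emph{split} if they begin with $za$ and $za'$ respectively, where $a$ and $a'$ are
selectors of different constructors. Stacks that begin with words that split clash in both
directions. Splitting is limited by the fact that, as long as a state contains a constructor,
(W1) determines the constructor of the next selector.

\begin{lemma}[Colouring]\label{lem:colour}
There is a map $\col$ from $\{1,\dots,m-1\}$ to $Q\cup\{*\}$ such that $E_b$ and $E_c$ do not
split whenever $\col(b)=\col(c)$.
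\end{lemma}

Fix such a map. For $1\le b<m$ and a colour $\gamma$, the \emph{key} $\kappa_\gamma(b)$ is the
shortest $z$ such that $E_b$ splits, just after the common prefix $z$, from some $E_c$ with
$\col(c)=\gamma$. If there is no such $z$, the key is a fresh symbol used for no other
purpose. Keys turn splitting into an equality: for $b\neq c$, the words $E_b$ and $E_c$ split
if and only if $\kappa_{\col(c)}(b)=\kappa_{\col(b)}(c)$ (Lemma~\ref{lem:keys}).

\paragraph*{Profiles}
Fix a finite alphabet of inner labels, each of rank at least $2$, a finite set of leaf
labels, and a number $r$. A \emph{data tree} is a finite ordered tree with these labels, in
which every inner node has as many children as its rank, and every leaf $b$ also carries
values $d_1(b),\dots,d_r(b)$. The values come from an infinite set, and only their equalities
matter.

An \emph{embedding} $\varphi$ of one data tree in another is an injective, label-preserving
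map on nodes with the following property: if $y$ is in the $k$-th subtree of $x$, then
$\varphi y$ is in the $k$-th subtree of $\varphi x$. It is \emph{separating} if, for all
leaves $b,c$ and all indices $\alpha,\beta$,
\[
d_\alpha(b)\neq d_\beta(c)\quad\text{implies}\quad
d_\alpha(\varphi b)\neq d_\beta(\varphi c).
\]

The \emph{profile} of $\pi$ is the following data tree. Its shape is the compressed prefix
tree of the stacks $S_1,\dots,S_m$. An inner node is a word $z$ that is continued, as a prefix
of these stacks, by at least two different letters. Its label consists of $\sg(z)$ and the set
of those letters. It has one child for each of them, in a fixed order of the letters. The
leaves are numbered $0,\dots,m-1$. Leaf $b$ is located at the stack $S_{b+1}$, and describes
the block $X_b$ that \emph{precedes} this stack. Its label records
\begin{itemize}
\item whether $b=0$ and whether $b=m-1$;
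\item the states at the first positions of $S_b$ and of $S_{b+1}$ in $s$;
\item if $b\ge1$, the colour $\col(b)$ and the truth values of $S_b\clash S_m$ and
  $S_m\clash S_b$.
\end{itemize}
For $b\ge1$ its values are $E_b$ and the keys $\kappa_\gamma(b)$, one for each colour. Leaf
$0$ carries fresh values. The sets of labels and the number $r=|Q|+2$ depend only on the
signature and on $N$.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\pi'$ and $\pi$ occur $m'$ and $m$ times in the shortest witness $s$, with
$1\le m'<m$. Then there is no separating embedding of the profile of $\pi'$ in the profile of
$\pi$.
\end{lemma}

Indeed, such an embedding $\varphi$ would make
$X_{\varphi0}X_{\varphi1}\cdots X_{\varphi(m'-1)}X_m$ a shorter witness. The blocks may be
reordered, and two equal coarse blocks may be replaced by different fine ones. We can
therefore dispense with preserving equalities between values, which is what makes the next
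lemma possible.

\begin{lemma}[Separating embeddings are unavoidable]\label{lem:wqo}
In every infinite sequence $P_0,P_1,\dots$ of data trees, with fixed label sets and fixed $r$,
there are $i<j$ and a separating embedding of $P_i$ in $P_j$.
\end{lemma}

To combine the two lemmas, start with the empty word and repeatedly append the selector that
most often follows it in $s$. The number of occurrences descends from $n+1$ to $1$, and each
step divides it by at most a constant. Read backwards, this gives a sequence of profiles of
controlled size with no separating embeddings, and such a sequence cannot be long.

\begin{theorem}[Short witnesses]\label{thm:short}
From the signature, $\Gamma$, $u$ and $v$ one can compute a number $M$ such that, if there is
a witness, then there is one of length at most $M$.
\end{theorem}

The algorithm of Theorem~\ref{thm:main} first tests whether $\Gamma$ has a solution in $\TT$.
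If it has one, the algorithm looks for a witness among the stacks of length at most $M$.

\section{Related work}\label{sec:related}

The arrangement of subtyping as promotion under a stack, followed by transitivity
elimination, resembles that of Pasquale and Garc\'ia-P\'erez \cite{PG26}, whose terminology
we borrow. Their subject is the
type safety of Hutchins' higher-order calculus \cite{Hut10}. They do not consider entailment,
and our proofs use none of their theorems.

Pottier \cite{Pot96} and Trifonov and Smith \cite{TS96} give sound approximations of
entailment. For structural subtyping, Henglein and Rehof prove entailment coNP-complete over
finite types \cite{HR97} and PSPACE-complete over recursive types \cite{HR98}. The latter
paper reads constraints as automata on paths, as our machine does, and proves the PSPACE lower
bound for the non-structural problem.

The closest work is that of Niehren and Priesnitz. They isolate a PSPACE-complete fragment
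\cite{NP99}. For signatures with one constructor, they show that the full problem is
equivalent to a universality problem for automata extended with word equations \cite{NP03},
whose decidability they leave open. Theorem~\ref{thm:witness} should be seen as a version of
their reduction for arbitrary signatures. Its proof uses the classical construction of
solutions from pairs of sets of bounds \cite{KPS94,PO95,PWO97}. The step beyond this line of
work is Section~\ref{sec:decision}.

Su, Aiken, Niehren, Priesnitz and Treinen prove that the full first-order theory of
non-structural subtyping is undecidable, and that it is decidable when all constructors are
unary \cite{SANPT02}. Dolan and Mycroft \cite{DM17} work with a differently constructed
lattice of types, and do not address the order studied here.

Our inner blocks are return words in the sense of Durand \cite{Dur98}. The proof of
Lemma~\ref{lem:wqo} combines Kruskal's theorem \cite{Kru60,NW63} with the leading-monomial
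method for ideals that are closed under renaming of variables. That method is due to Cohen
\cite{Coh67} and was developed in \cite{AH07,SS17,GL24}. We claim no novelty for it, and
include the short argument in the form that we need.

\section{Future work}

Our bound comes from Kruskal's theorem and K\"onig's lemma, and we do not claim that it is
primitive recursive. The exact complexity of entailment remains open, as does the existence
of a practical complete algorithm. We also leave open entailment with existentially
quantified variables on the right-hand side, which is needed to compare polymorphic
constrained types. A failure of such an entailment need not be described by one stack.

\section{Conclusion}\label{sec:conclusion}

Non-structural subtype entailment is decidable for all finite signatures, over finite,
regular and arbitrary types. Keeping the remaining stack at each term reduces the problem to
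comparisons between suffixes of one word. Exchanging blocks between two factorisations of that
word then bounds the length of a shortest witness.

\appendix

\section{Proofs of the results in the text}

\begin{proof}[\textbf{Lemma~\ref{lem:probes} (Probes)}]
Let $a$ and $b$ be the first letters of two stacks, and compare the lower probe of the first
with the upper probe of the second. The comparison of heads is $a^+\le b^-$. If both heads are
a constructor $f$, the comparison of the $j$-th children holds trivially unless
$a=b=(f,j)$, because otherwise one of the two children is extreme in the required direction.
This proves~(2).

For $a=(f,j)$ of sign $\delta$, the only non-trivial comparison between $p^+(as)$ and
$p^-(as')$ is $p^\delta(s)\le^\delta p^{-\delta}(s')$. It fails exactly when
$s\clash^\delta s'$. Induction on $z$ gives~(1). A verdict clashes with itself by definition,
so (3) follows from~(1).

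For (4), suppose that $p^+(s'')\le\tau$ and $\tau'\le p^-(s'')$. Then $\tau\le\tau'$ would
contradict~(3). Conversely, if $\tau\not\le\tau'$, then some comparison of heads fails at a
finite depth, and we use induction on that depth. At depth $0$, take
$s''=\langle\hd(\tau),\hd(\tau')\rangle$. Otherwise both heads are a constructor $f$, and the
comparison of some $j$-th children fails at a smaller depth. If $(f,j)$ is positive, apply
the induction hypothesis to $\tau_j\not\le\tau'_j$. If it is negative, apply it to
$\tau'_j\not\le\tau_j$. In both cases, prefix the resulting stack with $(f,j)$.
\end{proof}

\begin{proof}[\textbf{Theorem~\ref{thm:witness} (One meeting suffices)}]
Let $\rho$ be a solution with $\rho u\not\le\rho v$. By Lemma~\ref{lem:probes}(4), choose $s$
with $p^+(s)\le\rho u$ and $\rho v\le p^-(s)$. We claim that
\[
p^+(s_i)\le\rho t\quad(t\in A_i),\qquad\qquad \rho t\le p^-(s_i)\quad(t\in B_i).
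\]
This holds for $i=0$ because $\rho$ respects $\sqsubseteq$. Suppose that it holds for $i$,
and that $a_i$ is a selector of sign $\delta$. Comparing the selected children gives
$p^\delta(s_{i+1})\le^\delta\rho t$ for $t\in A_i/a_i$, and
$\rho t\le^\delta p^{-\delta}(s_{i+1})$ for $t\in B_i/a_i$. By the rule of the machine for
the sign $\delta$, the claim holds for $i+1$. Comparing heads now gives (W1). If
$t\in A_i\cap B_j$, then $p^+(s_i)\le\rho t\le p^-(s_j)$, which gives (W2).

Conversely, let $s$ be a witness. For $t\in N$, put
\[
\Lo(t)=\{\bot\}\cup\{p^+(s_i)\mid t\in A_i\},\qquad
\Up(t)=\{\top\}\cup\{p^-(s_i)\mid t\in B_i\}.
\]
We check that this system of bounds is closed, in the sense of Appendix~\ref{app:aux}.
Condition (a) holds because each $A_i$ is upward closed and each $B_i$ is downward closed.
Condition (b) follows from (W2). Condition (c) holds for two types by the definition of
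$\le$. It holds for two terms because $\Gamma$ has a solution and $\sqsubseteq$ is closed
under decomposition.

It remains to check (c) for a bound and a non-variable term $t$. The bounds $\bot\in\Lo(t)$
and $\top\in\Up(t)$ are immediate. Let $t\in A_i$ and $g=p^+(s_i)$. The heads are ordered by
(W1). Suppose that both are the constructor $f$.
\begin{itemize}
\item If $(f,j)$ is positive, then either $g_j=\bot$, or $a_i=(f,j)$, $g_j=p^+(s_{i+1})$ and
  $t_j\in A_{i+1}$. Hence $g_j\in\Lo(t_j)$.
\item If $(f,j)$ is negative, then either $g_j=\top$, or $a_i=(f,j)$, $g_j=p^-(s_{i+1})$ and
  $t_j\in B_{i+1}$. Hence $g_j\in\Up(t_j)$.
\end{itemize}
The case $t\in B_i$ is dual.

Lemma~\ref{lem:interp} gives a regular solution $\rho$ within these bounds, which is finite
if $\Gamma$ has a finite solution. So $\rho$ is a solution in $\TT$. Since $u\in A_0$ and
$v\in B_0$, we have $p^+(s)\le\rho u$ and $\rho v\le p^-(s)$. Hence $\rho u\not\le\rho v$.
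\end{proof}

\begin{proof}[\textbf{Proposition~\ref{prop:sat} (Satisfiability)}]
If there are non-variable terms $t\sqsubseteq t'$ with $\hd(t)\not\le\hd(t')$, there is no
solution. Otherwise the empty system of bounds is closed, and Lemma~\ref{lem:interp} computes
a regular solution as a finite graph. By the same lemma, $\Gamma$ has a finite solution if
and only if this solution is finite, which is a test for reachable cycles.
\end{proof}

\begin{proof}[\textbf{Lemma~\ref{lem:colour} (Colouring)}]
Let $\ell$ be the first position at which $A_\ell\cup B_\ell$ contains no term headed by a
constructor, or $\ell=n$ if there is none. Then $A_i=B_i=\emptyset$ for all $i>\ell$.

\emph{Step 1. If $\ell\le n-2$, then $y=a_\ell\cdots a_{n-2}$ occurs at a position smaller
than $\ell$.} Suppose not, and let $\hat s=a_0\cdots a_{n-2}a_n$. Its states are
$q_0,\dots,q_{n-1}$. It satisfies (W1), since that condition is vacuous at $n-1>\ell$. For
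(W2), let $A_i\cap B_j\neq\emptyset$. Then $i,j\le\ell$, and $i\neq j$ because $s$ is a
witness and $s_i\clash s_i$. The first difference between $s_i$ and $s_j$ involves two
positions that are at most $n-2$, since otherwise $y$ would occur at $\ell-|i-j|$. So
$\hat s_i\clash\hat s_j$ is equivalent to $s_i\clash s_j$, which is false. Thus $\hat s$ is a
shorter witness, a contradiction.

\emph{Step 2. The colours.} The word $E_{m-1}$ contains no verdict, so it ends before
position $n$. For $1\le b\le m-2$, the non-empty word $E_b$ ends earlier still, so it lies
within $a_0\cdots a_{n-2}$. Any occurrence in this range that starts at or after $\ell$ lies
within $y$, and by Step~1 it has a copy further left. Hence the leftmost occurrence of $E_b$
starts before $\ell$. Let $\col(b)$ be the state at that position. If $m\ge2$, put
$\col(m-1)=*$.

\emph{Step 3. Equal colours do not split.} Let $\col(b)=\col(c)$, and let $E_b$ and $E_c$
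begin with $za$ and $za'$, where $a\neq a'$. Then $b\neq c$, so $b,c\le m-2$. The leftmost
occurrences are at different positions, say $i<j<\ell$. Since the machine is deterministic,
$q_{i+k}=q_{j+k}$ for all $k\le|z|$. Also $j+|z|\le n-2$.

If $j+k=\ell$ for some $k\le|z|$, then $q_{j+k}$ contains no term headed by a constructor,
whereas $q_{i+k}$ does. This is impossible, so $j+|z|<\ell$. The common state at $i+|z|$ and
$j+|z|$ therefore contains a term headed by some constructor $f$. By (W1), the constructors
of $a$ and $a'$ are comparable with $f$, and so both equal $f$.
\end{proof}

\begin{proof}[\textbf{Lemma~\ref{lem:exchange} (Exchange)}]
We use primes for the objects defined from $\pi'$. Suppose that $\varphi$ is a separating
embedding of the profile of $\pi'$ in that of $\pi$. On leaves it is an injection from
$\{0,\dots,m'-1\}$ to $\{0,\dots,m-1\}$. The labels force $\varphi0=0$ and
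$\varphi(m'-1)=m-1$. Put $\varphi m'=m$, and define
\[
S^*_b=X_{\varphi b}X_{\varphi(b+1)}\cdots X_{\varphi m'}\quad(0\le b\le m'),\qquad
s^*=S^*_0 .
\]
The word $s^*$ is a stack. It uses each block of $s$ at most once and omits a non-empty one,
so it is shorter than $s$. Each position $i$ of $s^*$ comes from a position $\iota i$ of $s$,
which carries the same letter, and the map $\iota$ is injective. We show that $s^*$ is a
witness, which contradicts the choice of $s$.

\emph{Step 1. The state of $s^*$ at $i$ is the state of $s$ at $\iota i$.} For $b<m'$, the
labels say that $X_{\varphi b}$ and $X'_b$ are entered in the same state in $s$, and are left
in the same state. The blocks $X'_b$ are consecutive, and so are $X_{m-1}$ and $X_m$. Hence
$X_{\varphi b}$ is left in the state in which $X_{\varphi(b+1)}$ is entered. The block
$X_{\varphi0}$ is entered in the initial state. The claim follows by determinism, and it gives
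(W1) for $s^*$. Since states record signs, we also have
\begin{equation}\label{eq:sign}
\sg(X_{\varphi b})=\sg(X'_b)\qquad(b<m').
\end{equation}

\emph{Step 2. The word $E_{\varphi b}$ is a prefix of $S^*_b$.} This is clear for $b=m'$. If
it holds for $b+1$, then $S^*_{b+1}$ begins with $\pi$, because $\varphi(b+1)\ge1$. So $S^*_b$
begins with $X_{\varphi b}\pi=E_{\varphi b}$.

\emph{Step 3. For $0\le b,c<m'$, we have $S'_{b+1}\clash S'_{c+1}$ if and only if
$S_{(\varphi b)+1}\clash S_{(\varphi c)+1}$.} If $b=c$, both hold. Otherwise the leaves $b$
and $c$ lie in different subtrees, say the $k$-th and the $k'$-th, of an inner node $z$.
Their images lie in the $k$-th and $k'$-th subtrees of $\varphi z$, which has the same label.
So the two pairs of stacks have longest common prefixes of the same sign, followed by the same
two letters. Apply Lemma~\ref{lem:probes}(1,2).

\emph{Step 4. For $1\le b,c\le m'$, if $S^*_b\clash S^*_c$ then $S'_b\clash S'_c$.} We use
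downward induction on $b+c$. The case $b=c$ is Lemma~\ref{lem:probes}(3), so let $b\neq c$.
By Lemma~\ref{lem:windows}, the words $E_{\varphi b}$ and $E_{\varphi c}$ are equal or differ
at a position within both. There are three cases.
\begin{description}
\item[One of $b,c$ is $m'$.] The two words differ, since exactly one contains a verdict. By
  Step~2, $S_{\varphi b}\clash S_{\varphi c}$. Clashes with the last block are recorded in the
  leaf labels, so $S'_b\clash S'_c$.
\item[$b,c<m'$ and $E_{\varphi b}\neq E_{\varphi c}$.] By Step~2, the first difference
  between $S^*_b$ and $S^*_c$ lies within these two words, which consist of selectors. Since
  the stacks clash, the words split. By Lemma~\ref{lem:keys},
  $\kappa_{\col(\varphi c)}(\varphi b)=\kappa_{\col(\varphi b)}(\varphi c)$. As $\varphi$
  preserves colours and is separating, $\kappa'_{\col'(c)}(b)=\kappa'_{\col'(b)}(c)$. By
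  Lemma~\ref{lem:keys} again, $E'_b$ and $E'_c$ split. So $S'_b\clash S'_c$.
\item[$b,c<m'$ and $E_{\varphi b}=E_{\varphi c}$.] As $\varphi$ is separating, $E'_b=E'_c$.
  Thus $X_{\varphi b}=X_{\varphi c}$ and $X'_b=X'_c$. By \eqref{eq:sign}, these four blocks
  have the same sign $\delta$. Lemma~\ref{lem:probes}(1) gives
  $S^*_{b+1}\clash^\delta S^*_{c+1}$. The induction hypothesis gives
  $S'_{b+1}\clash^\delta S'_{c+1}$, and Lemma~\ref{lem:probes}(1) gives $S'_b\clash S'_c$.
\end{description}

\emph{Step 5. If $s^*_i\clash s^*_j$, then $s_{\iota i}\clash s_{\iota j}$.} We may assume
$i\neq j$. Let $i$ and $j$ lie in the blocks $X_{\varphi b}$ and $X_{\varphi c}$ of $s^*$. By
Step~2, both $s^*_i$ and $s_{\iota i}$ begin with the window $W(\iota i)$ defined in
Appendix~\ref{app:aux}, and likewise for $j$. If the two windows are different, then by
Lemma~\ref{lem:windows} they differ at a position within both. The two clashes are then
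equivalent.

Suppose that the windows are equal. They contain no verdict, since $\iota i\neq\iota j$. So
$b,c<m'$, and the common window is $Y\pi$, where $Y$ is what remains of either block. We have
\[
s^*_i=YS^*_{b+1},\quad s^*_j=YS^*_{c+1},\qquad
s_{\iota i}=YS_{(\varphi b)+1},\quad s_{\iota j}=YS_{(\varphi c)+1}.
\]
Let $\delta=\sg(Y)$. By Lemma~\ref{lem:probes}(1), $S^*_{b+1}\clash^\delta S^*_{c+1}$. Step~4
gives $S'_{b+1}\clash^\delta S'_{c+1}$, and Step~3 gives
$S_{(\varphi b)+1}\clash^\delta S_{(\varphi c)+1}$. A last use of Lemma~\ref{lem:probes}(1)
gives $s_{\iota i}\clash s_{\iota j}$.

By Steps~1 and~5, a violation of (W2) in $s^*$ at $i,j$ would be a violation in $s$ at
$\iota i,\iota j$. So $s^*$ is a witness.
\end{proof}

\begin{proof}[\textbf{Lemma~\ref{lem:wqo} (Separating embeddings are unavoidable)}]
Kruskal's theorem \cite{Kru60,NW63} states that finite ordered trees with labels in a
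well-quasi-order are well-quasi-ordered by homeomorphic embedding. We apply it with equality
on our finite sets of labels and the componentwise order on $\mathbb N^r$. Since inner labels
determine ranks, it takes the following form.
\begin{quote}
(K) Attach a vector in $\mathbb N^r$ to each leaf of each of $P_0,P_1,\dots$. Then there are
$i<j$ and an embedding $\varphi$ of $P_i$ in $P_j$ such that the vector at each leaf $b$ is
componentwise at most the vector at $\varphi b$.
\end{quote}
Embeddings compose, and they preserve the left-to-right order of leaves.

Suppose that no embedding of an earlier tree in a later one is separating. We may assume that
all values are rational numbers. Let $R_j$ be the polynomial ring over $\mathbb Q$ with a
variable $x_{b,\alpha}$ for each leaf $b$ of $P_j$ and each $1\le\alpha\le r$. The values in
$P_j$ form a point $d^j$ at which these polynomials can be evaluated. Order the variables
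first by the position of the leaf and then by $\alpha$, and order monomials
lexicographically. This is a well-order compatible with multiplication. An embedding
$\varphi$ of $P_i$ in $P_j$ induces a ring homomorphism $R_i\to R_j$ that sends
$x_{b,\alpha}$ to $x_{\varphi b,\alpha}$. It is strictly increasing on variables, so it is
injective and sends leading monomials to leading monomials.

Let $f_j\in R_j$ be the product of the differences $x-y$, over all pairs of variables $x<y$
that have different values at $d^j$. Then $f_j(d^j)\neq0$. Let $I_j$ be the ideal of $R_j$
generated by all $\varphi(f_i)$, where $i<j$ and $\varphi$ embeds $P_i$ in $P_j$. No such
$\varphi$ is separating, so each generator has a factor that vanishes at $d^j$. Hence
$f_j\notin I_j$.

The coset $f_j+I_j$ therefore does not contain $0$. Choose $g_j$ in it with the least possible
leading monomial $\mu_j$. No non-zero element of $I_j$ has a leading monomial that divides
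$\mu_j$, since subtracting a suitable multiple of it from $g_j$ would lower $\mu_j$.

Attach to each leaf $b$ of $P_j$ the exponents of $x_{b,1},\dots,x_{b,r}$ in $\mu_j$. By (K),
there are $i<j$ and an embedding $\varphi$ such that $\varphi(\mu_i)$ divides $\mu_j$. We have
$\varphi(f_i)\in I_j$ by definition, and $\varphi(I_i)\subseteq I_j$ because embeddings
compose. So $\varphi(g_i)$ is a non-zero element of $I_j$ with leading monomial
$\varphi(\mu_i)$. This is a contradiction.
\end{proof}

\begin{proof}[\textbf{Theorem~\ref{thm:short} (Short witnesses)}]
Let $e$ be the number of selectors. Consider data trees with the label sets and the number
$r$ used for profiles, up to renaming of the values in each tree. Call a sequence
$P_0,\dots,P_k$ \emph{bad} if each $P_i$ has at most $(e+1)^i$ leaves, and no $P_i$ has a
separating embedding in a later $P_j$.

Inner nodes have at least two children. So there are finitely many data trees with a given
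number of leaves, and they can be listed. The bad sequences, ordered by extension, thus form a
finitely branching tree whose branching is computable. By Lemma~\ref{lem:wqo} it has no
infinite branch, and by K\"onig's lemma it is finite. Exhaustive search therefore computes the
largest $K$ for which there is a bad sequence $P_0,\dots,P_K$. Put $M=(e+1)^K$.

Let $s=a_0\cdots a_n$ be a shortest witness. The empty word has $n+1$ occurrences in $s$.
Suppose that a word $\pi$ of selectors has $m\ge2$ occurrences. Each is followed by a letter,
and at most one by the verdict. So for some selector $a$, the number $m'$ of occurrences of
$\pi a$ satisfies
\[
1\le m'\le m\le em'+1\le(e+1)m'.
\]
Starting from the empty word, repeat this step until only one occurrence remains. The process
stops because the words grow and occur in $s$.

Keep one word for each number of occurrences that was met, and list these numbers as
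$1=m_0<m_1<\dots<m_k=n+1$. Then $m_{i+1}\le(e+1)m_i$, so $m_i\le(e+1)^i$. The $i$-th of the
corresponding profiles has $m_i$ leaves. By Lemma~\ref{lem:exchange}, these profiles form a
bad sequence. Hence $k\le K$ and $n+1\le M$.
\end{proof}

\begin{proof}[\textbf{Theorem~\ref{thm:main} (Entailment is decidable)}]
Use Proposition~\ref{prop:sat} to test whether $\Gamma$ has a solution in $\TT$. If it has
none, the entailment holds. Otherwise, by Theorems~\ref{thm:witness} and~\ref{thm:short}, it
holds if and only if none of the finitely many stacks of length at most $M$ is a witness.
Conditions (W1) and (W2) are decidable for each stack.
\end{proof}

\section{Auxiliary results}\label{app:aux}

A \emph{system of bounds} assigns to each $t\in N$ two finite sets $\Lo(t)$ and $\Up(t)$ of
finite types. Let $G$ be the set of all subtrees of these types. An \emph{item} is an element
of the disjoint union of $N$ and $G$. Every item other than a variable has a head and
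children, and we use the notation $C/a$ for sets of items too. For $t,t'\in N$ and
$g,g'\in G$, define
\[
t\lhd t'\iff t\sqsubseteq t',\qquad g\lhd g'\iff g\le g',
\]
\[
g\lhd t\iff g\in\Lo(t),\qquad t\lhd g\iff g\in\Up(t).
\]
The system is \emph{closed} if the following hold.
\begin{itemize}
\item[(a)] If $t\sqsubseteq t'$, then $\Lo(t)\subseteq\Lo(t')$ and $\Up(t')\subseteq\Up(t)$.
\item[(b)] If $g\in\Lo(t)$ and $g'\in\Up(t)$, then $g\le g'$.
\item[(c)] If $l\lhd w$ and neither item is a variable, then $\hd(l)\le\hd(w)$. If moreover
  both heads are the constructor $f$, then $l_j\lhd^{\sg(f,j)}w_j$ for all $j$.
\end{itemize}

\begin{lemma}[Interpolation]\label{lem:interp}
From a closed system of bounds one can compute a regular solution $\rho$ of $\Gamma$ such
that, for all $t\in N$, every member of $\Lo(t)$ is below $\rho t$ and every member of
$\Up(t)$ is above $\rho t$. If $\Gamma$ has a finite solution, then $\rho$ is finite.
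\end{lemma}

\begin{proof}
For $t\in N$, put $\DN t=\{l\mid l\lhd t\}$ and $\UP t=\{w\mid t\lhd w\}$. For $g\in G$, put
$\DN g=\UP g=\{g\}$. Extend both operations to sets by union. We first note that
\begin{equation}\label{eq:widen}
l\lhd w,\quad l'\in\DN l,\quad w'\in\UP w\qquad\text{imply}\qquad l'\lhd w'.
\end{equation}
Indeed, $\lhd$ is transitive through a middle item in $N$. This follows from the transitivity
of $\sqsubseteq$, from (a), or from (b), according to whether two, one or none of the outer
items are in $N$. If $l\in G$ then $l'=l$, and if $w\in G$ then $w'=w$, so no other instance
of transitivity is needed.

A \emph{gap} is a pair $(L,U)$ of sets of items with $l\lhd w$ for all $l\in L$ and $w\in U$.
Let $h_L$ be the join of the heads of the non-variable items of $L$, and let $h_U$ be the meet
of those of $U$. By (c), $h_L\le h_U$. We define a type $T(L,U)$. Its head is
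\[
\bot\ \text{ if }h_L=\bot,\qquad
\top\ \text{ if }h_L\neq\bot\text{ and }h_U=\top,\qquad
h_L\ \text{ otherwise.}
\]
This head lies between $h_L$ and $h_U$, and is monotone in both. If it is a constructor $f$,
then $h_L=h_U=f$, and each of $L$ and $U$ contains an item headed by $f$. In that case the
child selected by $a=(f,j)$ is
\[
T(\DN(L/a),\UP(U/a))\ \text{ if }\sg(a)=+,\qquad
T(\DN(U/a),\UP(L/a))\ \text{ if }\sg(a)=-.
\]
These pairs are gaps, by (c) and \eqref{eq:widen}. There are finitely many gaps, so $T(L,U)$
is regular and computable. By \eqref{eq:widen}, $(\DN t,\UP t)$ is a gap for each $t\in N$.
Put $\rho x=T(\DN x,\UP x)$ for the variables $x\in N$.

\emph{Monotonicity.} If $L\subseteq L'$ and $U\supseteq U'$, then $T(L,U)\le T(L',U')$. This
follows by coinduction. The heads are ordered, and the inclusions pass to the gaps of the
children, in the same direction for a positive selector and in the opposite direction for a
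negative one.

\emph{The assignment is a solution.} We show that $\rho t=T(\DN t,\UP t)$ by induction on
$t\in N$. For a non-variable $t$, both $h_L$ and $h_U$ equal $\hd(t)$, by (c) and because $t$
belongs to both sets. For a positive selector $a=(\hd(t),j)$, (c) and \eqref{eq:widen} give
$\DN((\DN t)/a)\subseteq\DN t_j$. The reverse inclusion holds because $t\in\DN t$. Likewise
$\UP((\UP t)/a)=\UP t_j$. For a negative selector, the same argument gives
$\DN((\UP t)/a)=\DN t_j$ and $\UP((\DN t)/a)=\UP t_j$. So the $j$-th child is
$T(\DN t_j,\UP t_j)=\rho t_j$, as required. Now $t\sqsubseteq t'$ implies
$\DN t\subseteq\DN t'$ and $\UP t\supseteq\UP t'$. By monotonicity, $\rho t\le\rho t'$.

\emph{The bounds hold.} We show by induction on $g\in G$, for all gaps at once, that $g\in L$
implies $g\le T(L,U)$ and that $g\in U$ implies $T(L,U)\le g$. The heads are ordered because
the head of $T(L,U)$ lies between $h_L$ and $h_U$. If they are the same constructor, each
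child of $g$ belongs to the gap of the corresponding child. It lies on the same side as $g$
for a positive selector, and on the other side for a negative one. The induction hypothesis
then applies. Since $\Lo(t)\subseteq\DN t$ and $\Up(t)\subseteq\UP t$, the bounds on $\rho t$
follow.

\emph{Finiteness.} Let $\theta$ be a finite solution, and follow the gaps along a branch of
$\rho x$. Call a gap \emph{anchored} if both of its sets meet $N$. If a gap is not anchored,
one of its sets is contained in $G$. One set of the next gap then consists only of children of
those types, and so on. The branch continues only while both sets contain an item headed by a
constructor. So it ends within a number of steps bounded by the greatest height in $G$.

If the gap of a child selected by $(f,j)$ is anchored, then both sets of the parent gap
contain a term of $N$ headed by $f$. In particular, the anchored gaps form an initial segment
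of the branch. We claim that the path to an anchored gap $(L,U)$ is also a path in
$\theta x$, and that the subtree $\tau$ at its end satisfies $\theta l\le\tau\le\theta w$ for
all $l\in L\cap N$ and $w\in U\cap N$. At the root this holds because $\theta$ respects
$\sqsubseteq$. In the inductive step, $\tau$ lies between two types headed by $f$, so its
head is $f$. Comparing the $j$-th children, and using again that $\theta$ respects
$\sqsubseteq$, gives the claim for the next gap. The anchored segment is therefore no longer
than the height of $\theta x$. So $\rho x$ has bounded height and is finite.
\end{proof}

For the last two lemmas, let $s=X_0\cdots X_m$ be cut at the occurrences of $\pi$, as in
Section~\ref{sec:decision}. If position $i$ lies in $X_b$, its \emph{window} $W(i)$ is the
suffix of $E_b$ that starts at $i$. For $b\ge1$, the word $E_b$ is itself a window.

\begin{lemma}[Windows]\label{lem:windows}
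No window is a proper prefix of another.
\end{lemma}

\begin{proof}
The cuts are exactly the occurrences of $\pi$. So $W(i)$ is the shortest prefix of $s_i$ of
the form $Y\pi$, with $Y$ a non-empty word of selectors, and it is all of $s_i$ if there is no
such prefix. A window that ends in a verdict is not a proper prefix of any window. If a window
$Y\pi$ is a prefix of $W(j)$, then it equals $W(j)$, by the minimality in the description of
$W(j)$.
\end{proof}

\begin{lemma}[Keys]\label{lem:keys}
Let $1\le b,c<m$ and $b\neq c$. Then $E_b$ and $E_c$ split if and only if
$\kappa_{\col(c)}(b)=\kappa_{\col(b)}(c)$.
\end{lemma}

\begin{proof}
Suppose that $E_b$ and $E_c$ split just after $z$. If $E_b$ split from some $E_d$ of colour
$\col(c)$ after a shorter prefix, then $E_c$ would split from $E_d$ at the same place, contrary
to Lemma~\ref{lem:colour}. So $\kappa_{\col(c)}(b)=z$, and symmetrically
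$\kappa_{\col(b)}(c)=z$.

Conversely, suppose that the two keys are equal. They are not fresh symbols, because
$b\neq c$, so they are a word $z$. Then $E_b$ begins with some $za$, and some $E_d$ of colour
$\col(c)$ begins with $za'$, where $a$ and $a'$ have different constructors. Also $E_c$ begins
with some $za''$. Since $E_c$ and $E_d$ have the same colour, $a''$ and $a'$ have the same
constructor. Hence $E_b$ and $E_c$ split.
\end{proof}

\end{document}
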